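\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\bc}{\mathbf c}
\newcommand{\jx}{\langle\hat x\rangle}

\begin{document}

\title[Nonexistence for the $\sigma_k$-Yamabe problem]{The $\sigma_k$-Yamabe problem is not always solvable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Conformal geometry; fully nonlinear equation; $\sigma_k$-Yamabe problem; nonexistence}
\subjclass[2020]{Primary 53C18; Secondary 35J60, 53C21.}

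\begin{abstract}
We give a negative answer to the $\sigma_k$-Yamabe problem for every $k\ge3$. If $n\ge C_*k$, where $C_*$ is an absolute constant, there are smooth metrics on $\Sp^n$, arbitrarily close to the round metric in $C^2$, whose conformal classes contain no metric of constant $\sigma_k$-curvature.
\end{abstract}

\maketitle

\section{Introduction}

Consider a closed Riemannian manifold $(M,g)$ of dimension $n\ge3$, with Schouten tensor
\[
A_g=\frac1{n-2}\Big(Ric_g-\frac{R_g}{2(n-1)}g\Big).
\]
Its $\sigma_k$-curvature $\sigma_k(A_g)$ is the $k$-th elementary symmetric function of the eigenvalues of $g^{-1}A_g$.

\begin{definition}
The metric $g$ is \textbf{$k$-admissible} if $g^{-1}A_g$ belongs at every point to the cone $\Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\}$.
\end{definition}

The $\sigma_k$-Yamabe problem, which originates in the work of Viaclovsky \cite{V1}, asks whether every $k$-admissible metric is conformal to a $k$-admissible metric $\hat g$ with
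\begin{equation}\label{eq:Y}
\sigma_k(A_{\hat g})=\text{constant}.
\end{equation}

For $k=1$ the answer is yes, by the work of Yamabe, Trudinger, Aubin and Schoen; see \cite{Sch}. Chang, Gursky and Yang \cite{CGY} treated $k=2$, $n=4$. Locally conformally flat manifolds were handled by Guan--Wang \cite{GW2} and Li--Li \cite{LL1}. The case $k>n/2$ is due to Gursky--Viaclovsky \cite{GV}, and the case $k=n/2$ to Trudinger--Wang \cite{TW3} and Li--Nguyen \cite{LN1}. Ge--Wang \cite{GeW} solved the problem for $k=2$, $n>8$, and Sheng--Trudinger--Wang \cite{STW} solved it for $2\le k\le n/2$ whenever the equation is variational; see also \cite{GWW}. By Branson--Gover \cite{BG}, this means that $k\le2$ or that $g$ is locally conformally flat. The case $3\le k<n/2$ on general manifolds was left open.

In high dimensions the set of solutions can be noncompact. This was shown by Brendle \cite{Br} and Brendle--Marques \cite{BM} for $k=1$, and by Deng--Lu--Wei \cite{DLW} for $k=2$. In those cases a minimizer still exists. We prove that for $k\ge3$ the set of solutions can be empty.

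\begin{theorem}\label{main}
There is an absolute constant $C_*$ with the following property. Let $k\ge3$ and $n\ge C_*k$. Every $C^2$ neighborhood of the round metric on $\Sp^n$ contains a $C^\infty$ metric $g$, with positive definite Schouten tensor, such that no smooth metric conformal to $g$ satisfies \eqref{eq:Y}.
\end{theorem}

Thus the $\sigma_k$-Yamabe problem is solvable in all dimensions if and only if $k\le2$. Chen, Guo and He \cite{CGH} proved local estimates for the more general equation $\sigma_k(A_g)+\alpha\sigma_{k-1}(A_g)=f$, $k\ge 3$, and asked about existence on locally conformally flat manifolds. Theorem \ref{main} shows that without conformal flatness, existence fails already for $\alpha=0$ and $f=1$. We have not tried to optimize $C_*$, and the following question remains.

\begin{problem}
For a given $k\ge3$, what is the lowest dimension in which existence fails?
\end{problem}

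We now describe the proof. Near the round metric, a solution looks like a standard bubble with some center $\xi$ and scale $\lambda$, and it must satisfy a balancing condition of Pohozaev type, as in the compactness theory for $k=1$ \cite{KMS}. To second order in the perturbation, this condition reads $d\Psi=0$ for a positive function $\Psi(\xi,\lambda)$ that vanishes at infinity. Such a function has a maximum, so we need a non-variational effect that competes with $\Psi$.

We obtain it from a very thin layer carrying trace-free Schouten curvature of size $a$. The layer makes no appreciable contribution to $\Psi$, and bubbles with $\lambda\gg\sqrt a$ do not see it. However, an admissible tensor restricts to an element of $\Gamma_{k-1}$ along the layer. For $k\ge3$ this is a real constraint on bubbles with $\lambda\ll\sqrt a$. It leads to an obstacle problem, and the balancing condition becomes
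\[
d\Psi+c_*a^k\lambda^{n-2k}\big(m(\xi)\,d\log\lambda+\omega(\xi)\cdot d\xi\big)\approx0 .
\]
For a suitable layer the added one-form is not closed. We then design a second perturbation for which $\Psi$ has a ridge along an infinite helix with $\lambda\to0$. On each turn the circulation of the added form exceeds the loss in $\Psi$, and the balancing condition fails everywhere.

The finite-dimensional reduction near the sphere follows Ambrosetti--Malchiodi \cite{AM}. Products of a radial polynomial and a quadratic Weyl tensor were introduced by Brendle \cite{Br}. The obstacle problem plays the role of the nonlinear Green's function of Li--Nguyen \cite{LN2}.

Section 2 contains background and the properties of $\Psi$. Section 3 treats the obstacle problem. In Section 4 we define the metrics and state the a priori estimates, which are proved in Sections 5 and 6. Theorem \ref{main} is proved in Section 7.

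\section{Preliminaries}

Throughout, $k\ge3$, $n\ge100k$, and $n$ exceeds a large absolute constant. We put
\[
N=n-2k,\qquad b=n/k-2,\qquad \langle x\rangle=(1+|x|^2)^{1/2}.
\]
Constants may depend on $n$ and $k$ unless they are called absolute.

\subsection{Known results}
The function $F=(\sigma_k/\binom nk)^{1/k}$ is concave on $\Gamma_k$. If $B\in\Gamma_k$, then $F(B)\le\tr B/n$, and the restriction of $B$ to any hyperplane lies in $\Gamma_{k-1}$. On $\overline\Gamma_2$ we have $|B|\le\tr B$. Set
\[
S_g[v]=\nabla^2v-\frac{|\nabla v|^2}{2v}g+vA_g,\qquad G_g(v)=F(g^{-1}S_g[v])-\frac1{2v}.
\]
The metric $\hat g=v^{-2}g$ has Schouten tensor $S_g[v]/v$. After normalizing the constant, an admissible solution of \eqref{eq:Y} is a solution of
\begin{equation}\label{eq:G}
G_g(v)=0,\qquad S_g[v]\in\Gamma_k .
\end{equation}
We use the following results.

\begin{enumerate}
\item[(K1)] \cite{GW1,Ch} If $g$ is $C^4$-close to the flat metric on $B_1$ and $v\ge1$ solves \eqref{eq:G}, then $|\nabla\log v|+|\nabla^2\log v|\le C$ on $B_{1/2}$.
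\item[(K2)] \cite{LL1} For a smooth positive solution of \eqref{eq:G} on flat $\R^n$, the metric $v^{-2}dx^2$ is a M\"obius image of the round metric.
\item[(K3)] \cite{G}, see also \cite{DLN}. Let $\underline v>0$ be smooth and admissible on a closed Euclidean ball, with $G(\underline v)\ge0$. Then there is a smooth solution $v\ge\underline v$ with the same boundary values.
\item[(K4)] \cite{Sa}, in the form of \cite[Theorem 1.2]{LZ}. Consider equations $\mathcal F(\partial^2u,\partial u,u,x)=0$ on $B_1$ that, near $(0,0,0)$, are uniformly elliptic and uniformly smooth in the first three variables. Suppose that $\sup|u|$, $\sup|\mathcal F(0,0,0,\cdot)|$ and the $C^\alpha$ seminorm of $\mathcal F$ in $x$ tend to zero. Then the viscosity solutions $u$ are bounded in $C^{2,\alpha}(B_{1/2})$ and tend to zero in $C^2(B_{1/2})$.
\item[(K5)] \cite{TW1} A continuous function $w$ is $k$-convex if $\partial^2w\in\overline\Gamma_k$ in the viscosity sense. The measure $\sigma_k(\partial^2w)dx$ extends to a nonnegative measure $\nu_k[w]$ for such functions, weakly continuous under locally uniform convergence. The equation $\nu_k[w]=0$ agrees with its viscosity form and satisfies the comparison principle.
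\item[(K6)] \cite{V2,Han} If $\bar g$ is conformal to the round metric and $Y$ is a conformal vector field, then $\int\sigma_k(A_{\bar g})\dv_{\bar g}Y\,dv_{\bar g}=0$.
\end{enumerate}

\subsection{The reduced function}
Identify $\Sp^n$ with $\R^n\cup\{\infty\}$. For $p=(\xi,\lambda)\in\R^n\times(0,\infty)$ put
\[
P_p=\frac{2\lambda}{\lambda^2+|x-\xi|^2},\qquad g_p=P_p^2dx^2,\qquad D=(\lambda\partial_\lambda,\lambda\partial_\xi),\qquad X=D\log P_p .
\]
Then $\Sp_p=(\Sp^n,g_p)$ is a unit sphere, $X_0,\dots,X_n$ are its coordinate functions, and $X(\infty)=(1,0,\dots,0)$. We identify the spheres $\Sp_p$ with one another through the coordinate $(x-\xi)/\lambda$. Unless otherwise indicated, norms and integrals are taken on $\Sp_p$.

Let $h$ be a field of trace-free symmetric endomorphisms. Let $W[h]$ be its linearized Weyl tensor, $h^T$ its transverse traceless part on $\Sp_p$, and $\mathcal P=\nabla^*\nabla+2$. Define
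\[
Q_h(p)=\int\langle\mathcal Ph^T,h^T\rangle,\qquad
\Psi_h(p)=\frac{Q_h(p)+\beta_*\|W[h]\|_{2}^2}{8n(n-1)(n-2)},\qquad \beta_*=\frac{2(k-1)}{(n-3)(n-4)}.
\]
Pointwise norms of $W[h]$ will be Euclidean, so that
\begin{equation}\label{eq:DW}
\|W[h]\|_2^2=\int_{\R^n}|W[h]|^2P_p^{n-4}dx,\qquad D\|W[h]\|_2^2=(n-4)\int_{\R^n}X|W[h]|^2P_p^{n-4}dx .
\end{equation}

\begin{lemma}\label{lem:Q}
(a) $0\le Q_h\le\|W[h]\|_2^2/n$.

(b) The bilinear forms associated with $Q$ and $DQ$ are bounded by $C\|W[h]\|_2\|h'\|_2$. Both $Q_h$ and $DQ_h$ are bounded quadratic forms in $W[h]\in L^2$, continuous along weakly convergent sequences.

(c) Suppose that $W[h]/\|W[h]\|_2$, written in the coordinate $(x-\xi)/\lambda$, converges in $L^2_{loc}(\R^n)$ to a constant tensor, possibly zero. Then $\liminf\lambda\partial_\lambda\log\Psi_h\ge4$.
\end{lemma}

\begin{proof}
On transverse traceless tensors of the unit sphere we have $\mathcal P\ge2(n+1)$ and the standard formula
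\[
\|W[h]\|_2^2=\frac{n-3}{n-2}\int\langle\mathcal Ph^T,(\mathcal P+n-2)h^T\rangle .
\]
This gives (a), and shows that $\|W[h]\|_2\asymp\|h^T\|_{H^2}$.

The form $Q$ is given by a pseudodifferential operator of order two. The derivative $D_iQ$ is obtained by varying $h$ along $\mathcal L_Yh$, with $Y=\nabla X_i$. Since $\mathcal L_Y$ has a scalar and skew principal symbol, $D_iQ$ is also of order two. Both forms depend only on $h^T$, so (b) follows, using Rellich's theorem.

For a constant Weyl tensor, $\Psi$ is a multiple of $\lambda^4$. In (c), the rest of the measure $|W|^2P_p^{n-4}dx$ concentrates at $\infty$, where $X_0=1$. Now use (b), \eqref{eq:DW} and $n-4\ge4$.
\end{proof}

The linearization of $G_{g_p}$ at $v=1$ is $\mathcal L_0=\frac1n(\Delta+n)$. Let $\mathcal G_0$ be its Green's function modulo the kernel.

\begin{lemma}\label{lem:LS}
Suppose that $\kappa=\|h\|_{C^{2,\alpha}}$ is small. There is $\tilde v=1+O_{C^{2,\alpha}}(\kappa)$ such that $\int\tilde vX=0$ and $G_{g_pe^h}(\tilde v)\in\operatorname{span}\{X_i\}$. The vector $\bc=-\int XG_{g_pe^h}(\tilde v)$ satisfies
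\begin{equation}\label{eq:LS}
|\bc-D\Psi_h(p)|\le C\kappa\|h\|_{H^2}^2 .
\end{equation}
If $\mathcal L$ is the linearization at $\tilde v$ and $\int\varphi X=0$, then
\begin{equation}\label{eq:green}
\varphi(x)=\int\big(\mathcal G_0(x,\cdot)+O(\kappa\dist(x,\cdot)^{2-n})\big)\mathcal L\varphi,\qquad
\Big|\int X\mathcal L\varphi\Big|\le C\kappa\|\mathcal L\varphi\|_1 .
\end{equation}
\end{lemma}

\begin{proof}
The implicit function theorem gives $\tilde v$. The coefficients of $\mathcal L-\mathcal L_0$ are $O(\kappa)$ in $C^\alpha$. Levi's parametrix therefore leaves an error kernel $O(\kappa\dist^{\alpha-n})$, and a Neumann series gives \eqref{eq:green}.

By $H^2$ estimates, $\tilde v-1$ is $O(\|h\|_{H^2})$ in $H^2$ and differs from its linear part by $O(\kappa\|h\|_{H^2})$. The linear part of $\bc$ is a multiple of $\int X\dv\dv h=0$. It remains to compute the quadratic part of $\bc$.

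Replace $h$ by $th$ and consider the metrics $\tilde v^{-2}g_pe^{th}$. Their scalar curvature has zero first variation. After a family of diffeomorphisms, their first variation is therefore $h^T$. Let $R^{(2)}$ be the coefficient of $t^2$ in the scalar curvature, and let $\mathring A=\mathcal Ph^T/(2n-4)$. Expanding $F$ at $\frac12I$, we find that the quadratic part of $\bc$ is
\[
-\frac1{2n(n-1)}\int XR^{(2)}+\frac{k-1}{n(n-1)}\int X|\mathring A|^2 .
\]
The Bianchi identity gives $\int Y(R)=-\frac n{n-2}\int\langle\mathring{Ric},\mathcal L_Yg\rangle$ for any metric. Taking $Y=\nabla X_i$, we obtain $\int XR^{(2)}=-DQ_h/(4n-8)$.

The linearization $\mathcal R^{cd}_{ab}=-2(\nabla_{[a}\nabla^{[c}+\delta_{[a}^{[c})(h^T)_{b]}^{d]}$ of the curvature operator satisfies the second Bianchi identity. Integrating by parts twice and using $\nabla^2X+Xg_p=0$, we get $\int X\delta^{abef}_{cdgh}\mathcal R_{ab}^{cd}\mathcal R_{ef}^{gh}=0$. This says that
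\[
4(n-2)(n-3)\int X|\mathring A|^2=\int_{\R^n}X|W[h]|^2P_p^{n-4}dx .
\]
Together with \eqref{eq:DW}, this proves \eqref{eq:LS}.
\end{proof}

\subsection{A model profile}
Write $x=(y,z)\in\R^3\times\R^{n-3}$. Let $W_0$ be the direct sum, in the variables $z$, of $\lfloor(n-3)/4\rfloor$ copies of a fixed nonzero algebraic Weyl tensor on $\R^4$. Put $H_{ij}(z)=-\frac13(W_0)_{iajb}z_az_b$, so that $W[H]=W_0$.

If a function $\Phi$ is radial about some point in each slice $\{y\}\times\R^{n-3}$, then
\begin{equation}\label{eq:Wlow}
|W[\Phi H]|\ge c|\Phi| .
\end{equation}
Indeed, restrict the linearized curvature tensor to the hyperplane of the slice orthogonal to the radial direction. There $d\Phi$ vanishes and $\partial^2\Phi$ is a multiple of the metric. So the Weyl part of the restriction is $\Phi$ times that of $W_0$, which is nonzero for large $n$.

Let $r_1=\sqrt{3/2}$ and let $R_0$ be large. Choose a smooth $\varkappa>0$, equal to $1$ on $[0,r_1]$, such that $\varsigma=-r\varkappa'/\varkappa$ is nondecreasing, equals $11$ on $[1.3,R_0]$, and equals $2n$ near infinity. On $[0,1.3]$ the choice is independent of $n$ and $R_0$. On $[R_0,\infty)$ we require the first three derivatives of $\varsigma$ in $\log r$ to be at most $1/R_0$ in size. For $R\ge1$ and small $\vartheta$ set
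\[
f_{R,\vartheta}(r)=(f_0+\vartheta f_1)(r)\,\varkappa(r/R),\qquad f_0=\tfrac15(12-9r^2+2r^4),\qquad f_1=3-2r^2 .
\]
The polynomial $f_0$ is positive. The positive critical points of $r^2f_0$ are a maximum at $1$ and a minimum at $\sqrt2$, and $r\partial_r\log(r^2f_0)<10$. For $q=(q',l)\in\R^{n-3}\times(0,\infty)$ put
\[
\psi(q)=\psi_{R,\vartheta}(q)=\Psi_{f_{R,\vartheta}(|z|)H}\big((0,q'),l\big),\qquad\psi_0=\Psi_H(0,1).
\]

\begin{lemma}\label{lem:model}
There are absolute constants $\vartheta_0,s_0,c,C>0$ such that the following holds for $n$ large, $R_0$ large depending on $n$, $R\ge1$ and $|\vartheta|\le\vartheta_0$.
\begin{enumerate}
\item[(a)] In $\{|q|\le r_1\}$ the function $\psi$ has a unique critical point $q_*=(0,l_*)$, and $|l\nabla_q\log\psi|\ge c|q-q_*|$. Put $\psi_*=\psi(q_*)$. As $n\to\infty$, the functions $l_*$ and $\psi_*/\psi_0$ of $(\log R,\vartheta)$ converge in $C^1$ to the maximum point and maximum value of $r^4(f_0+\vartheta f_1)^2$ on $[0,r_1]$.
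\item[(b)] $|\partial_\vartheta\log\psi|+|(q\cdot\nabla_q+R\partial_R)\log\psi|\le C$ and $-1\le R\partial_R\log\psi\le5n$.
\item[(c)] If $|q|\ge r_1$, then $\partial_\vartheta\log\psi\le\frac1{10}$. If also $R\le e^{s_0}$, then $q\cdot\nabla_q\log\psi\le-c$.
\item[(d)] $\partial_\vartheta\log\psi\to0$ as $R_0\to\infty$, uniformly on $\{|q|\ge\sqrt{R_0}\}$.
\item[(e)] $l\partial_l\log\psi\ge3$ if $l\le c(n,R_0)(1+|q'|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
First let $f>0$ satisfy $|(r\partial_r)^jf|\le C_jf$ with absolute constants. We claim that
\begin{equation}\label{eq:largen}
\Psi_{fH}\big((0,q'),l\big)=\psi_0\,l^4f(|q|)^2(1+o(1))\qquad(n\to\infty),
\end{equation}
uniformly in $q$. We have $|W_0|^2\asymp n$, while $|H|\le C|z|^2$ and $|\partial H|\le C|z|$ with $C$ absolute. The pure trace part of $\partial^2f$ does not contribute to the Weyl tensor. Hence $|W[fH]-fW_0|\le Cn^{-1/2}f|W_0|$. For the probability measure proportional to $P_p^{n-4}dx$, the ratio $|z|/|q|$ tends to $1$ in probability, and each of its fixed positive or negative moments stays bounded. Thus
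\[
\|W[fH]-f(|q|)W_0\|_2=o(f(|q|)\|W_0\|_2).
\]
On $\Sp_{(0,1)}$ the tensor $H$ is transverse traceless, so $Q_H\ge2n\|H\|_2^2\ge c\|W_0\|_2^2/n$ with $c$ absolute. By Lemma \ref{lem:Q}(a), the error is therefore negligible in both terms of $\Psi$. This proves \eqref{eq:largen}. Differentiating $W[fH]((0,q')+lx)$ gives absolute bounds, relative to $\Psi$, for all derivatives in $|q|\partial_{q'}$ and $l\partial_l$. By interpolation, \eqref{eq:largen} may be differentiated, also with respect to parameters in $f$.

Suppose that $|q|\le\sqrt{R_0}R$. Replacing $\varsigma$ by $11$ on $[R_0,\infty)$ changes $\psi$ and its derivatives by a relative error that tends to zero as $R_0\to\infty$. In this range, (a)--(c) follow from \eqref{eq:largen}. Note that $l^4f(|q|)^2$ has no critical points with $q'\ne0$, and that $f_1\le0$ on $[r_1,\infty)$.

Suppose that $|q|\ge\sqrt{R_0}R$, and let $R_0\to\infty$ with $n$ fixed. The share of $\{|z|\le R_0^{1/4}R\}$ in $\int f^2P_p^{n-4}dx$ tends to zero, by comparison with the region $|z|\asymp R_0^{1/3}R$. The derivatives $\partial_\vartheta$, $q\cdot\nabla_q+R\partial_R$ and $R\partial_R$ correspond to multiplying $f$ by
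\[
u=\frac{f_1}{f_0+\vartheta f_1},\qquad u=2+r\partial_r\log(f_0+\vartheta f_1),\qquad u=\varsigma(r/R),
\]
respectively. On $\{r\ge R_0^{1/4}R\}$ these multipliers tend to $0$, tend to $6$, and lie in $[11,2n]$, and their derivatives in $\log r$ tend to zero. By \eqref{eq:Wlow}, $W[ufH]=uW[fH]+o(\|W[fH]\|_2)$ in $L^2$. Along a subsequence, $u$ converges almost everywhere on $\Sp_p$ to a constant $\bar u$. By Lemma \ref{lem:Q}(b), the derivative of $Q$ is $2\bar uQ+o(\psi)$. So the derivative of $\log\psi$ is, up to $o(1)$, twice an average of values of $u$. This proves (b) and (c).

For (d), use the same comparison to discard $\{|z|\le R_0^{1/4}\}$. Part (e) follows from Lemma \ref{lem:Q}(c), since $|\partial W[fH]|\le C|W[fH]|/(1+|z|)$.
\end{proof}

\section{An obstacle problem}

Call a smooth function $0\le T\le1$ \emph{tame} if $|\partial^j\log T|\le C_j(1+|\log T|)^{j+1}$ wherever $T>0$. The usual bump functions built from $e^{-1/t}$ are tame. If $\lambda\to0$ and $T(x)\ge\lambda^C$, then $T=(1+o(1))T(x)$ on $B(x,\lambda^c)$ for each $c>0$.

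Let $\Pi=\{x_n=0\}$, and fix a nonzero constant trace-free symmetric tensor $B_0$ on $\Pi$. Let $E$ be the product of $B_0$ and a nonzero smooth function of compact support. For $\xi\in\Pi\setminus\supp E$, the inversion $\hat x=(x-\xi)/|x-\xi|^2$ preserves $\Pi$. Let $E_\xi$ be the covariant tensor $E$ written in this coordinate. In this section we drop the hat.

Let $\mathcal K_\xi(E)$ be the set of continuous $k$-convex functions $w\le0$ on $\R^n$ such that
\begin{equation}\label{eq:obst}
\partial^2(w|_\Pi)+E_\xi\in\overline\Gamma_{k-1}
\end{equation}
in the viscosity sense. The condition is automatic outside $\supp E_\xi$. The set $\mathcal K_\xi(E)$ is closed under maxima. It does not contain $0$, because $k-1\ge2$. Put
\[
w_\xi=\sup\mathcal K_\xi(E),\qquad m(\xi)=\int d\nu_k[w_\xi],\qquad\omega(\xi)=2\int x\,d\nu_k[w_\xi].
\]

\begin{lemma}\label{lem:obst}
The function $w_\xi$ belongs to $\mathcal K_\xi(E)$, and $\nu_k[w_\xi]$ is supported in $\supp E_\xi$. The functions $m$ and $\omega$ are continuous, and $m>0$. Locally uniformly in $\xi$,
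\begin{equation}\label{eq:asym}
w_\xi=-c_{n,k}\,m(\xi)^{1/k}|x|^{-b}(1+o(1))\qquad(|x|\to\infty),
\end{equation}
and this expansion may be differentiated twice.
\end{lemma}

\begin{proof}
The function $-\langle x\rangle^{-b}$ is strictly $k$-convex. So a large multiple of it lies in $\mathcal K_\xi(E)$, and $w_\xi\ge-C\langle x\rangle^{-b}$. Likewise, subtracting $C\varepsilon\langle x\rangle^{-b}$ compensates for a change of size $\varepsilon$ in $E_\xi$. Hence $w_\xi$ depends continuously on $\xi$ in the uniform norm, and is Lipschitz in the directions parallel to $\Pi$.

The upper semicontinuous regularization of $w_\xi$ is subharmonic and has the same Lipschitz property. Its mollifications in those directions are semiconvex in $x_n$ and converge uniformly, so it is continuous. It agrees with $w_\xi$ outside a polar set. The complement of a polar set is dense in every hyperplane, so the two functions agree everywhere. By Dini's theorem, $w_\xi\in\mathcal K_\xi(E)$. Perron's argument gives $\nu_k[w_\xi]=0$ outside $\supp E_\xi$, and (K5) gives the continuity of $m$ and $\omega$.

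By the strong maximum principle $w_\xi<0$, and then $w_\xi\le-c|x|^{-b}$ near infinity by comparison. Let $\supp E_\xi\subset B_r$. On any half-space disjoint from $B_r$, compare $w_\xi$ with its reflection. This gives $w_\xi(x)\ge w_\xi(x')$ whenever $|x|\ge|x'|+2r$. Hence $w_\xi(x)$ lies between the spherical means of $w_\xi$ at the radii $|x|\pm2r$. It follows that $t^bw_\xi(t\,\cdot)$ subconverges, locally uniformly away from $0$, to a radial solution $-c|x|^{-b}$. By (K5) and the divergence structure of $\sigma_k$, $c^k$ is a fixed multiple of $m(\xi)$. Every restriction of $\partial^2(-|x|^{-b})$ to a hyperplane lies in the open cone $\Gamma_{k-1}$. So the equation is elliptic at this function, and (K4) gives $C^2$ convergence. The same argument applies along convergent sequences of points $\xi$.
\end{proof}

We will need smooth approximations of $w_\xi$. Mollify it parallel to $\Pi$, then in $x_n$ at a much smaller scale, and subtract a small multiple of $\langle x\rangle^{-8}$. This gives smooth functions $\underline w\le0$, as close as we like to $w_\xi$ in the norm $\sup\langle x\rangle^8|\cdot|$, such that for some $c,C>0$ and $i\le2$,
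\begin{equation}\label{eq:approx}
|\partial^i\underline w|\le C\langle x\rangle^{-8-i},\qquad\partial^2\underline w-c\langle x\rangle^{-10}I\in\Gamma_k,\qquad\partial^2(\underline w|_\Pi)+E_\xi\in\Gamma_{k-1}.
\end{equation}

The next lemma is the source of the non-variational behavior.

\begin{lemma}\label{lem:nonclosed}
One can choose $E$ as a sum of one or two terms, each a multiple of $B_0$ by a tame radial bump, supported in disjoint closed balls, with the following property. On some line segment in $\Pi$ outside these balls, $dm\ne N\omega\cdot d\xi$ as distributions.
\end{lemma}

\begin{proof}
Let $E_1,E_2$ be two such terms. Denote by $w,m,\omega$ the objects for $E_1$, and by $\tilde w,\tilde m,\tilde\omega$ those for $E_1+E_2$. Then $\tilde w_\xi\le w_\xi$. We claim that, locally uniformly in $\xi$,
\begin{equation}\label{eq:gron}
|\tilde\omega-\omega|\le C(\tilde m-m).
\end{equation}
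By \eqref{eq:asym}, outside a large ball $B_r$ the function $w_\xi-\tilde w_\xi\ge0$ solves a linear uniformly elliptic equation. Let $\varepsilon$ be its minimum on $\partial B_{2r}$. By the Harnack and Schauder estimates, its $C^2$ norm near this sphere is $O(\varepsilon)$. Since $\sigma_k$ is a double divergence, $|\tilde\omega-\omega|\le C\varepsilon$. By comparison, $\tilde w_\xi\le(1+c\varepsilon)w_\xi$ outside $B_{2r}$. So \eqref{eq:asym} gives $\tilde m\ge(1+c\varepsilon)^km$, and \eqref{eq:gron} follows.

Suppose that the lemma fails for both $E_1$ and $E_1+E_2$. By \eqref{eq:gron} and Gronwall's inequality, $\tilde m-m$ vanishes either everywhere or nowhere outside the two balls. We choose $E_2$ so that neither holds.

Fix $E_1$ and a point $\xi_0\notin\supp E_1$. Take a small closed ball $B\subset\Pi$ close to $\xi_0$ and not containing it. On the image of $B$ under the inversion at $\xi_0$ we have $\partial^2(w_{\xi_0}|_\Pi)\in\Gamma_{k-1}$, by \eqref{eq:asym}. So there is $\varepsilon>0$ such that $\tilde w_{\xi_0}=w_{\xi_0}$ whenever $E_2=\varepsilon\zeta B_0$, with $0\le\zeta\le1$ supported in $B$.

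Now let $\zeta=1$ at the points of $B$ at distance at least $t$ from $\partial B$, and let $\xi_1$ be at distance $t$ from $B$. By convexity, decreasing $\zeta$ enlarges $\mathcal K_{\xi_1}$ and so, by \eqref{eq:asym}, decreases the mass. We may therefore compare with a single bump of radius $t$ centered at distance $3t$ from $\xi_1$. By scaling, $\tilde m(\xi_1)\ge c\varepsilon^kt^{4k-n}$. This exceeds $m(\xi_1)$ for small $t$.
\end{proof}

Fix this $E$, and write $y=(y_1,y')$ with $y'=(y_2,y_3)$. After a rigid motion of $\Pi$, the segment lies on the $y_2$-axis, and $0$ is in the support of the distribution $N\omega_2-\partial_2m$ on it. For a function $\tau(y')$ define the continuous one-form
\[
\Theta=c_*e^{N\tau}(m\,d\tau+\omega\cdot dy),\qquad c_*=2^{N+k-1}\Big/k\binom nk,
\]
near $0$ in $\R^3\times\{0\}\subset\Pi$.

For every small $d>0$, there are a smooth closed curve $\gamma$ of unit speed in $\{y_1=0,\ |y'|<d/100\}$ and a smooth $\tau$ with $\|\tau\|_{C^1}\le1$ such that
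\begin{equation}\label{eq:circ}
\bar\Theta:=\frac1{|\gamma|}\int_\gamma\Theta>0 .
\end{equation}
To see this, let $\gamma$ be simple and follow the $y_2$-axis near $0$, and let $\tau$ be supported near $0$. The integral differs from its value for $\tau=0$ by $\frac{c_*}N\langle N\omega_2-\partial_2m,e^{N\tau}-1\rangle$, which can be made nonzero. So one of the two integrals is nonzero, and we orient $\gamma$ accordingly.

\section{The metrics and the a priori estimates}

Our metrics are
\[
g=g_{(0,1)}e^h,\qquad h=h^\sharp+h^\flat,
\]
and depend on a parameter $a\to0$. The other constants are fixed first, in the order
\begin{equation}\label{eq:order}
\alpha_0;\quad d;\quad\gamma,\tau;\quad\Lambda;\quad d_1;\quad\ell_1;\quad R_0;\quad K .
\end{equation}
Here $\alpha_0$, $d$, $d_1\le d$ and $\ell_1$ are small, while $\Lambda$, $R_0$ and $K$ are large.

\subsection{The layer}
Extend $E$ to $\R^n$ by multiplying it by a tame cutoff in $x_n$ with small support. Define $\delta$ by $\delta^{\alpha_0}=a^{100n}$, and set
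\[
\chi(t)=(1+t^2/\delta^2)^{-\alpha_0/2},\qquad Z''=\chi,\quad Z(0)=Z'(0)=0,\qquad h^\sharp=-2(n-2)\,aZ(x_n)E .
\]
With $\alpha=\alpha_0/(200n)$ we have
\begin{equation}\label{eq:layer}
\|h^\sharp\|_{C^1(\R^n)}+\|h^\sharp\|_{H^2(\R^n)}\le Ca^{100n},\qquad\|h^\sharp\|_{C^2(\R^n)}\le Ca,\qquad\|h^\sharp\|_{C^{2,\alpha}(\R^n)}\le C\sqrt a .
\end{equation}
The Schouten tensor of $e^{h^\sharp}$ is $a\chi(x_n)E+O(a^{100n})$.

\subsection{The helix}
We take $h^\flat=\Phi H$, where $\Phi\ge0$ consists of a main piece near $0$ and one or two auxiliary pieces, all with disjoint supports.

Each auxiliary piece is $\Phi=a^{n/2}T$, where $T$ is a tame radial bump equal to $1$ near a component of $\supp h^\sharp$. On these pieces we set $L=1$ and $s=0$.

For the main piece, fix a smooth function $\beta$ that vanishes on $(-\infty,-2]$, equals $1$ on $[-1,\infty)$, has $\beta'>0$ in between, and equals $e^{-1/(t+2)}$ just to the right of $-2$. Fix a smooth function $\tilde s$ on $(-\infty,0)$ that vanishes on $(-\infty,-1]$, has $\tilde s'>0$ on $(-1,0)$, and equals $1/|t|$ near $0$. For $y_1<0$ put
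\[
s=\tilde s(y_1/d_1),\qquad R=\frac{e^s}{1+s},\qquad\Xi=\beta(y_1/d_1)\beta(-|y'|/d),\qquad t=\frac{2NK}{\bar\Theta}s .
\]
Choose a smooth periodic function $\varpi$ with $|\dot\varpi+\Theta(\dot\gamma)-\bar\Theta|\le\bar\Theta/10$. With $\zeta=\beta(-2|y'|/d)$, set
\[
U=-\Lambda|y'-\zeta\gamma(t)|^2+\zeta\varpi(t)+\Lambda y_1 .
\]
By Lemma \ref{lem:model}(a), we can define small functions $\vartheta,\vartheta^0$ on $\{\Xi>0,\ y_1<0\}$ by
\[
\psi_*(R,\vartheta)=\psi_0e^{y_2+U/K},\qquad\psi_*(R,\vartheta^0)=\psi_0e^{y_2}.
\]
Finally, put
\begin{gather*}
L=\frac{\ell_1\sqrt a\,e^{-s+\tau}}{l_*(R,\vartheta^0)},\qquad
\mathcal A^2=\frac K{\psi_0}\,a^k(\ell_1\sqrt a\,e^{-s})^N\,\Xi^2e^{-y_2},\\
\Phi=\mathcal AL^{-2}f_{R,\vartheta}(|z|/L)\,\beta(-|z|/d),\qquad T=\Xi\,e^{-s}\beta(-|z|/d),
\end{gather*}
and extend $\Phi$ and $T$ by zero to $y_1\ge0$. The function $T$ is tame.

Regard $L$ and $\vartheta$ as functions of $(s,y)$. By Lemma \ref{lem:model}(a), for large $K$,
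\begin{equation}\label{eq:param}
|\partial_s\log L+1|\le\tfrac1{100},\qquad0\le\partial_{y_2}\vartheta\le1,\qquad|\partial_y\vartheta|+|\partial_y\log L|\le C,
\end{equation}
with $C$ absolute. Moreover, $|\partial_s\vartheta|$ is bounded independently of $R_0$ and $K$, and $|\partial_s\vartheta|\le1$ where $|y'|\ge d$.

Differentiation gives
\begin{align}
|\partial^jh^\flat|&\le C_j\Phi\,(|z|+L)^2\Big(\frac1{|z|+L}+(1+|\log T|)^2\Big)^j,\label{eq:h1}\\
|\partial^jh^\flat|&\le C_j\,a^{n/4-3-j/2}\,T^{1/2}e^{-2ns/5}.\label{eq:h2}
\end{align}
For \eqref{eq:h2}, note that the main piece is the product of $\mathcal AL^{-6}$, a polynomial in $(z,L,\vartheta)$, the outer cutoff, and $\varkappa(|z|/RL)$, and that $RL\asymp\sqrt a/(1+s)$. In particular, $h^\flat$ is smooth across $y_1=0$. So $g$ is a smooth metric on $\Sp^n$, and it tends to the round metric in $C^{2,\alpha}$ as $a\to0$.

From now on $\Psi=\Psi_{h^\flat}$. Put $\mathcal M=a^{n-7/2}$. By \eqref{eq:Wlow} and \eqref{eq:h1},
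\begin{equation}\label{eq:mass}
\int_{\R^n}|W[h^\flat]|^2dx\asymp\mathcal M,\qquad\int_B|W[h^\flat]|^2dx\le C\mathcal M\sup_BT,\qquad\Psi(p)\ge c\mathcal M\lambda^{n-4},
\end{equation}
for every ball $B$ and for bounded $\xi$ and $\lambda$.

\subsection{The estimates}
Suppose that, along a sequence $a\to0$, there are solutions $\hat g\in[g]$ of \eqref{eq:G}. We pass to subsequences freely, and $o(\cdot)$ refers to this sequence. The next three lemmas are proved in Sections \ref{s:bubble}, \ref{s:rough} and \ref{s:fine}.

\begin{lemma}\label{lem:bubble}
There are $p=(\xi,\lambda)$ such that $\hat g=v^{-2}g_pe^h$, where $v\le C$, $\int vX=0$, and $v\to1$ in $C^2_{loc}(\Sp_p\setminus\{\infty\})$. Either $p$ converges in $\R^n\times(0,\infty)$ and $v\to1$ in $C^2(\Sp_p)$, or $p$ tends to a point of $\R^n\cup\{\infty\}$.
\end{lemma}

If $p\to\infty$, we change the chart by an inversion centered at a point of $\Pi$ outside $\supp h$. So in the second alternative we may assume that $\lambda\to0$ and that $\xi$ converges.

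\begin{lemma}\label{lem:rough}
In the first alternative, $D\Psi=o(\Psi)$ at $p$. In the second, $\lambda\partial_\xi\Psi=o(\Psi)$ and $\lambda\partial_\lambda\Psi\le o(\Psi)$.
\end{lemma}

\begin{lemma}\label{lem:fine}
Assume that $\lambda\to0$, that $\xi=(y,z)$ lies in the main piece of $\{\Phi>0\}$, that $|z|+L(y)=O(\lambda)$, and that $\Psi=O(a^k\lambda^N)$. Put $\ell=\lambda/\sqrt a$. There are positive constants $\ell_0$, $C_0$, and $\ell_\varepsilon\le\ell_0$ for each $\varepsilon>0$, all independent of $d$ and of the later constants in \eqref{eq:order}, such that for small $a$:
\begin{enumerate}
\item[(a)] if $\ell\ge\ell_0$, then $|\lambda\partial_\lambda\Psi|+|\partial_\xi\Psi|=o(\Psi)$;
\item[(b)] if $\ell\le\ell_0$, then $|\lambda\partial_\lambda\Psi|+|\partial_\xi\Psi|\le C_0\min(\Psi,a^k\lambda^N)$;
\item[(c)] if $\ell\le\ell_\varepsilon$, then
$|\lambda\partial_\lambda\Psi+c_*a^k\lambda^Nm(y)|+|\partial_\xi\Psi+c_*a^k\lambda^N\omega(y)|\le\varepsilon a^k\lambda^N$.
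\end{enumerate}
\end{lemma}

\section{$C^0$, $C^1$ and $C^2$ estimates}

The metrics $g$ are not bounded in $C^3$, so (K1) is not available in the layer. We use the two-point method of Ishii and Lions \cite{IL} instead.

\begin{lemma}\label{lem:IL}
Let $g$ be a smooth metric on $B_2$ with $\|g-dx^2\|_{C^2}\le\varepsilon$, where $\varepsilon$ is small. Let $e^{-2u}g$ be smooth and $k$-admissible, with Schouten tensor $A$.

(a) If $F(g^{-1}A)\le1$, then $[u]_{C^{2/3}(B_{1/2})}\le C$.

(b) If $F(g^{-1}A)\le\varepsilon$ and $\operatorname{osc}u\le\varepsilon$, then $|\nabla u|\le C\varepsilon$ on $B_{1/2}$.
\end{lemma}

\begin{proof}
Recall that $A=\nabla^2u+du\otimes du-\frac12|\nabla u|^2g+A_g$. Let $r=\dist(x,x')$ be small. Identify the tangent spaces by parallel transport, and let $e$ be the direction from $x'$ to $x$. For increasing $\phi$, the second variation formula bounds the Hessian of $\phi(r)$ in the direction $(\zeta,\zeta')$ from above by
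\begin{equation}\label{eq:2var}
\phi''\langle\zeta-\zeta',e\rangle^2+\frac{\phi'}r|(\zeta-\zeta')^\perp|^2+Cr\phi'(|\zeta|^2+|\zeta'|^2).
\end{equation}

(a) On $B_1$ replace $g$ by $(1-|x|^2)^{-2}g$ and $u$ by $u-\log(1-|x|^2)$. The new background is complete with bounded negative curvature, and still $F(g^{-1}A)\le1$. Let $\phi(r)=C_1(r^{2/3}+r)$ with $C_1$ large. Suppose that $u(x)-u(x')-\phi(r)$ is somewhere positive. Its supremum is attained, because the original $u$ is uniformly continuous and $\log(1-|x|^2)$ is $3$-Lipschitz in the new metric.

At a maximum, $\nabla u=\phi'e$ at both points. The trace of $A(x)$ on $e^\perp$ is positive, so $\phi'\le2/r+C$. Since $\phi'\ge C_1$, the distance $r$ is small and $\theta:=r\phi'\le3$. Let $O$ be the reflection in $e^\perp$ and put $\sigma=1+\theta/10$. Apply \eqref{eq:2var} with $\zeta=\sigma O\zeta'$. Up to a bounded error, $A(x')-\sigma^2OA(x)O$ is bounded below by the diagonal form with entries
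\[
r^{-2}\big(\tfrac12\theta^2(\sigma^2-1)-\theta(\sigma-1)^2\big)\ \text{ on }e^\perp,\qquad
r^{-2}\big(\tfrac14\theta(\sigma+1)^2-\tfrac12\theta^2(\sigma^2-1)\big)\ \text{ on }e .
\]
Both are at least $c\theta^3r^{-2}\ge c'C_1^3$. Since $A(x)\in\Gamma_k$, this contradicts $F(A(x'))\le1$.

(b) Suppose that $B\in\Gamma_k$ and $B(e,e)\le-t<0$, and let $B'$ be the restriction of $B$ to $e^\perp$. Averaging $B$ with $OBO$ shows that $B'\in\Gamma_k$ and $\sigma_k(B')>t\sigma_{k-1}(B')$. The roots of $s\mapsto\sigma_k(B'-sI)$ are then positive, and the sum of their reciprocals is $(n-k)\sigma_{k-1}(B')/\sigma_k(B')<n/t$. Hence $B'-\frac tnI\in\Gamma_k$.

Let $x_0\in B_{1/2}$ and $\phi(r)=C_1\varepsilon(r-r^{3/2}/4)$. A positive maximum of $u(x)-u(x')-\phi(r)-16\varepsilon|x-x_0|^2$ on $\overline B_1\times\overline B_1$ would be interior, with $r\le C/C_1$. There $t:=-\phi''/2\ge cC_1^{3/2}\varepsilon$ and $A(x)(e,e)\le-t$. Taking $\zeta=(\zeta')^\perp$ in \eqref{eq:2var} gives
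\[
A(x')\ge\big(A(x)|_{e^\perp}\oplus2t\big)-C(\varepsilon+C_1^2\varepsilon^2)I .
\]
For $C_1$ large and then $\varepsilon$ small, we get $F(A(x'))\ge t/n-C\varepsilon>\varepsilon$, a contradiction. Taking $x=x_0$ proves (b).
\end{proof}

\subsection{Proof of Lemma \ref{lem:bubble}}\label{s:bubble}
Write $\hat g=v_0^{-2}g$. At a minimum point of $v_0$ the equation gives $v_0\le1+o(1)$. Rescale at this point by the factor $\min v_0$. By Lemma \ref{lem:IL}(a), the rescaled conformal factors converge locally uniformly to a positive viscosity solution $V$ of \eqref{eq:G} on flat $\R^n$. If $\min v_0$ does not tend to zero, the convergence is uniform on the sphere.

We show that $V$ is smooth. The condition to be a subsolution is convex in the $2$-jet, so it is equivalent to a family of linear elliptic inequalities with constant coefficients. Hence mollifications of $V$ are subsolutions. Apply (K3) to them on a small ball $B=B(x_0,r)$. The resulting solutions are subharmonic, so they lie below the harmonic extensions of their boundary values. By (K1) and the Evans--Krylov theorem, they converge to a solution $\tilde V\ge V$ that is smooth in $B$ and equals $V$ on $\partial B$.

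For $c<\frac12\min_{\overline B}V$ and $r$ small, $V_1=c(1+|x-x_0|^2/r^2)$ is a strict subsolution lying below $V$. By convexity, $(1-t)\tilde V+tV_1$ is a strict subsolution for $0<t\le1$. It lies below $V$ on $\partial B$ and cannot touch $V$ from below inside. Letting $t$ decrease to $0$ gives $\tilde V\le V$. Thus $V$ is smooth.

By (K2), $V^{-2}dx^2$ is round. This gives $p$ with $v\to1$ locally uniformly. Since $h\to0$ in $C^{2,\alpha}$, (K4) improves the convergence to $C^2$. The function $v_0^{-(n-2)/2}$ is a supersolution for the conformal Laplacian of $g$, and comparison with the Green's function gives $v\le C$. By dominated convergence and a degree argument, we can move $p$ by $o(1)$ in the hyperbolic metric so that $\int vX=0$. \qed

\medskip
When $\lambda\to0$, put $\rho=\lambda+\dist_{g_p}(\cdot,\infty)$ and $\hat x=(x-\xi)/|x-\xi|^2$. Then $\rho\asymp\min(1,\lambda\jx)$. Since $\lambda\asymp\min v_0$,
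\begin{equation}\label{eq:vlow}
v\ge c\rho^2 .
\end{equation}
The Schouten tensor of $g_pe^h$ is $O(\rho^{-2})$. Integrating $|S|\le\tr S$ against a cutoff and using $v\le C$, we get
\begin{equation}\label{eq:L1}
\int_{\{\rho\le r\}}\big(|\nabla^2v|+|\nabla v|^2/v\big)\le Cr^{n-2}.
\end{equation}

\section{Balancing estimates}

\subsection{A basic inequality}
Consider a splitting $h=h'+h''$ with $\kappa=\|h'\|_{C^{2,\alpha}(\Sp_p)}\to0$. Let $\tilde v$, $\bc$ and $\mathcal L$ be given by Lemma \ref{lem:LS} for $h'$. Put $\varphi=v-\tilde v$ and $|\varphi|_2=|\varphi|+|\nabla\varphi|+|\nabla^2\varphi|$. By concavity,
\begin{equation}\label{eq:mu}
\mu:=\mathcal L\varphi+G_{g_pe^{h'}}(\tilde v)+e\ge0,
\end{equation}
where
\[
e=C\Big(|h''|\big(1+|\nabla^2v|+|\nabla v|^2/v\big)+|\nabla h''|\big(1+|\nabla v|+|\nabla h''|\big)+|\nabla^2h''|\Big).
\]
Wherever $|\varphi|_2$ and $|h''|_2$ are small, we also have $\mu\le C|\varphi|_2^2+Ce$.

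Suppose that $\int e\le C\eta$, and that either $\|h''\|_{H^2}\le\eta$ or $\supp h''$ shrinks to $\infty$ in $\Sp_p$. Put $M=\int\mu+|\bc|+\eta$. By \eqref{eq:green},
\begin{equation}\label{eq:bal0}
\Big|\bc+\int X\mu\Big|\le C(\kappa M+\eta),\qquad\int_{B_r}|\varphi|\le CMr^2\quad\text{for every ball }B_r\subset\Sp_p .
\end{equation}
On compact sets away from $\infty$ we have $|\varphi|_2\to0$, and interior estimates give $\|\varphi\|_{H^2}\le CM$. So the integral of $\mu$ over such a set is $o(M)+O(\eta)$. Hence
\begin{equation}\label{eq:bal}
\bc=-\Big(\int\mu\Big)(1,0,\dots,0)+o(M)+O(\eta),\qquad M\asymp|\bc|+\eta\asymp\int\mu+\eta .
\end{equation}
In the first alternative of Lemma \ref{lem:bubble}, this argument applies on the whole sphere and gives $\bc=O(\eta)$.

Let $r_0=\lambda^{1/(2n)}$. We will mostly use the following two splittings.

\medskip\noindent\textbf{Case (A).} $\lambda\ge a^{10}$. Take $h'=h^\flat$. By \eqref{eq:layer} we can take $\eta=a^{80n}$.

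\medskip\noindent\textbf{Case (B).} $\lambda=O(\sqrt a)$, the point $\xi$ stays away from $\supp h^\sharp$, and $\|h^\flat\|_{C^3(B(\xi,2r_0))}\le\lambda^{30}$. Let $h'$ be $h^\flat$ cut off between the radii $r_0$ and $2r_0$ about $\xi$. By \eqref{eq:layer}, \eqref{eq:h2} and \eqref{eq:L1}, we can take $\eta=a^{n/5}\lambda^{n-3}$.

\medskip
In both cases $\kappa\le C(a\lambda)^9$. We also have $\|h'\|_{H^2}^2\le(a\lambda)^{-6}\Psi$. This follows from \eqref{eq:Wlow} and \eqref{eq:h1} where $T\ge(a\lambda)^{10n}$, and from \eqref{eq:h2} and \eqref{eq:mass} elsewhere. In Case (B), \eqref{eq:DW} and Lemma \ref{lem:Q}(b) give
\[
|D\Psi-D\Psi_{h'}|\le Ca^{2n/5}(\lambda/r_0)^{n-4}+Ca^{n/5}(\lambda/r_0)^{n/2}\Psi^{1/2}.
\]
Recall that $N\le n-6$. So \eqref{eq:LS} yields
\begin{equation}\label{eq:cPsi}
|\bc-D\Psi|+\eta=\begin{cases}o(\lambda\Psi)&\text{in Case (A)},\\ o\big(\lambda(\Psi+a^k\lambda^N)\big)&\text{in Case (B)}.\end{cases}
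\end{equation}

\subsection{The neck}
In this subsection we are in Case (A) or (B), $\lambda\to0$, and $\xi$ stays away from $\supp h^\sharp$. Let $j=\lfloor2n/5\rfloor$, so that $j\ge b+3$. By \eqref{eq:h2}, $\|h^\flat\|_{C^j(\R^n)}\le a^3$. Taylor expansion at $\xi$ and the smallness of $h^\flat$ on $B(\xi,2r_0)$ give
\begin{equation}\label{eq:neckh}
\jx^i|\partial_{\hat x}^ih^\flat|\le Ca^2\jx^{-j}+C\lambda^{30},\qquad i\le2 .
\end{equation}
The inequality $F\le\tr/n$ gives $(\Delta+n)(v-1)\ge-C|\tr A-n/2|$ for the metric $g_pe^h$. The layer contributes only $o(a\lambda^{-2})$ to the right side, because $E$ is trace-free. On compact sets away from $\infty$ we have $|v-1|\le C(\kappa+M)\le C\lambda^5$. The maximum principle on a small ball about $\infty$ and the Green's function bound now give
\begin{equation}\label{eq:upper}
v\le1+o(a)\jx^{-j}+C\lambda^5 .
\end{equation}

Let $g_\xi=|x-\xi|^{-4}e^h$, which is a perturbation of $d\hat x^2$. Put
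\[
V_0=1+\lambda^2|\hat x|^2,\qquad V=V_0v,\qquad w=(V-V_0)/a .
\]
Then $\hat g=4\lambda^2V^{-2}g_\xi$, and the equation becomes
\begin{equation}\label{eq:V}
F(S_{g_\xi}[V])=2\lambda^2/V .
\end{equation}
In particular, $\nabla^2V+VA_{g_\xi}\in\Gamma_k$. For bounded $\hat x$ we have $A_{g_\xi}=a\chi E+o(a)$.

\begin{lemma}\label{lem:neck}
Suppose that the layer lies in $\{|\hat x|<r/2\}$, with $r\ge1$, and that $v\le1-\theta$ on $\{|\hat x|=r\}$, where $\theta\ge ca$ and $(\lambda r)^2=o(\theta)$. Then $M\ge c'\theta^k(\lambda r)^N$.
\end{lemma}

\begin{proof}
Define $r'\gg r$ and $\rho'=\lambda r'$ by $\theta(r/r')^b=C_1\rho'^2$, with $C_1$ a large constant. Let $B(t)=t^{-b}+t^{-b-1}$ and
\[
\overline V=1+2\rho'^2-\tfrac\theta8\big(B(|\hat x|/r)-B(r'/r)\big).
\]
By \eqref{eq:upper}, $V\le\overline V$ on the boundary of $\{r\le|\hat x|\le r'\}$. The Euclidean Hessian of $\overline V$ lies outside $\Gamma_k$, at distance at least $c\theta r^{b+1}|\hat x|^{-b-3}$. This dominates the errors in \eqref{eq:neckh}. So $V-\overline V$ has no positive interior maximum, and $V\le\overline V$.

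It follows that $\varphi\le-\rho'^2/2$ on $\{r'/4\le|\hat x|\le r'/2\}$. By \eqref{eq:bal0}, $M\ge c\rho'^n=c'\theta^k(\lambda r)^N$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:rough}}\label{s:rough}
In Case (A) the lemma follows from \eqref{eq:bal} and \eqref{eq:cPsi}. So let $\lambda\le a^{10}$.

\medskip\noindent\emph{Suppose that Case (B) holds.} It suffices to show that $M\ge ca^k\lambda^N$. Indeed, \eqref{eq:bal} and \eqref{eq:cPsi} then give $\Psi\ge ca^k\lambda^N$, and the lemma follows as before.

Choose $x_0\in\Pi$ and $r>0$ such that $E\ne0$ on the closed disc $|x''-x_0|\le r$, where $x=(x'',x_n)$. On the cylinder $|x''-x_0|\le r$, $|x_n|\le4/C_1$, consider
\[
\overline w=\theta\big(-1+4|x''-x_0|^2/r^2+C_1|x_n|-C_1^2x_n^2/8\big),
\]
with $|x_n|$ smoothed in $\{|x_n|\le\delta\}$. By \eqref{eq:upper}, $w<\overline w$ on the boundary. At a positive interior maximum of $w-\overline w$ we would have $\nabla^2\overline w+\chi E+o(1)\in\Gamma_k$. Where $|x_n|>\delta$, this tensor has negative trace if $C_1$ is large. Where $|x_n|\le\delta$, its tangential part is $\chi E+O(\theta C_1)+o(1)$, which is not in $\Gamma_{k-1}$ if $\theta$ is small. Hence $w\le\overline w$, and $w\le-c$ on a fixed ball.

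Locally $w\le o(1)$ and $\Delta_{g_\xi}w\ge-o(1)$. So $w\le-c'$ on a large fixed sphere, and Lemma \ref{lem:neck} gives $M\ge ca^k\lambda^N$.

\medskip\noindent\emph{Suppose that Case (B) fails.} We derive a contradiction. First we describe $W[h]$ on $B=B(\xi,2\lambda^{3/4})$.

Suppose that $\xi$ stays away from the layer. By \eqref{eq:h2} and tameness, at $\xi$ we have $T\ge c\lambda^{60}$ and $(\sqrt a\,e^{-s})^n\ge c\lambda^{75}$. Hence $\Phi(\xi)\ge\lambda^{300}$. By \eqref{eq:Wlow} and \eqref{eq:h1}, $W[h]$ is constant on $B$ up to a relative error $o(1)$.

Suppose instead that $\xi$ approaches the layer. On $B$ we have $W[h]=a^{n/2}W_0+a'\chi W_1+o(|W[h]|)$. Here $a'\ge0$ is a constant, by tameness of $E$, and $W_1$ is a fixed multiple of $W[x_n^2B_0]$. The tensors $W_0$ and $W_1$ are linearly independent, since only the first has a nonzero Weyl part on $\Pi$. Put $\bar\chi=\chi(|\xi_n|+\lambda)$. As $\alpha_0\to0$, the ratio $\chi/\bar\chi$ tends to $1$ in $L^2$ of the probability measure proportional to $P_p^{n-4}dx$, uniformly in $\xi,\lambda,\delta$. Its $L^{2n}$ averages over $B(\xi,r)$, $r\ge\lambda$, are bounded.

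In both situations $|W[h]|\ge c\lambda^{n/20}$ on $B$, and $W[h]$ is close to a constant tensor in relative $L^2$ norm. We fix $\alpha_0$ so that this error is small.

Now make a quadratic change of coordinates near $\xi$, cut off at unit distance, so that the $1$-jet of $h$ vanishes at $\xi$. This diffeomorphism tends to the identity. Absorb its conformal factor into $v$, and readjust $p$ as in Lemma \ref{lem:bubble}. On $B$, the tensor $W[h]$ changes by $o(|W[h]|)$, by \eqref{eq:layer} and \eqref{eq:h1}. Let $h'$ be the new $h$, cut off between the radii $\lambda^{3/4}$ and $2\lambda^{3/4}$. Then
\[
\kappa\le C\lambda^{1/2},\qquad\|h'\|_{H^2}^2\le|\log\lambda|^C\Psi_{h'},\qquad\Psi_{h'}\ge c\lambda^{n/10+4}.
\]
By \eqref{eq:L1} we may take $\eta=\lambda^{(n-2)/4}=o(\Psi_{h'})$. So \eqref{eq:LS} and \eqref{eq:bal} give $\lambda\partial_\lambda\Psi_{h'}\le o(\Psi_{h'})$. But $W[h']$ is close to a constant tensor, so $\lambda\partial_\lambda\Psi_{h'}\ge3\Psi_{h'}$ by Lemma \ref{lem:Q}(b). This is a contradiction. \qed

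\subsection{Proof of Lemma \ref{lem:fine}}\label{s:fine}
Call a constant \emph{universal} if it is independent of $d$ and of the later constants in \eqref{eq:order}.

If $s(x)\le s(\xi)-1$ on the main piece, then $|x-\xi|\ge c(1+s(x))^{-2}$. Since $L(y)=O(\lambda)$, \eqref{eq:h2} gives
\begin{equation}\label{eq:flat}
|\partial^ih^\flat(x)|\le C\lambda^{2n/5}+Ca^{n/5}|x-\xi|^{n^2},\qquad i\le4 .
\end{equation}
So Case (B) is available when $\ell$ is bounded above, and Case (A) is available when $\ell$ is bounded below. In both, $M=O(a^k\lambda^N)$.

\medskip\noindent\emph{Step 1: there is no second bubble.} We show that $\min v\to1$. Otherwise $v\le1-c$ at a minimum point $x_1$, and $\rho_*:=\rho(x_1)\to0$. Put $u=v^{-(n-2)/2}$ and $r_*=\min(v(x_1),\rho_*)$. By Lemma \ref{lem:IL}(a), $u-1\ge cu(x_1)$ on a ball of radius $cr_*$ about $x_1$.

The function $u$ is a supersolution for the conformal Laplacian of $g_pe^h$, and $u\ge1-o(1)$ by \eqref{eq:upper}. By \eqref{eq:neckh}, the Green potential of the zeroth order coefficient on $\{\rho\le C\rho_*\}$ is $o(1)$. Comparison with the Green's function on this ball gives
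\[
u-1\ge c\,v(x_1)^{-(n-2)/2}(r_*/\rho_*)^{n-2}-o(1)\ge c'
\]
on a sphere $|\hat x|=r$ with $r\asymp\rho_*/\lambda$ that encloses the layer. The last inequality uses \eqref{eq:vlow}. Lemma \ref{lem:neck} now gives $M\ge c\lambda^N$, which contradicts $M=O(a^k\lambda^N)$.

\medskip\noindent\emph{Step 2: proof of (a).} Use Case (A). Let $\zeta\ge0$ be a cutoff equal to $1$ on the layer and vanishing near $0$ and $\infty$. On the ball of small fixed radius $\rho_0$ about $\infty$ in $\Sp_p$, consider
\[
\underline v=\tilde v+C_1aZ(x_n)\zeta-\theta\big(2-\dist(\cdot,\infty)^2/\rho_0^2\big),\qquad\theta=o(1).
\]
On $\Sp_p$ the curvature of the layer is $O(\ell^{-2}\chi)+O(\eta)$. If $C_1\ell^{-2}$ is small, the equation is uniformly elliptic at $\underline v$, and
\[
G_{g_pe^h}(\underline v)\ge(cC_1-C)\ell^{-2}\chi\zeta+c\theta\rho_0^{-2}-C(|\bc|+\eta).
\]
This determines universal constants $C_1$ and $\ell_0$. For $\theta\ge CM$, the function $\underline v$ is a strict subsolution and lies below $v$ on the boundary. By Step 1, it lies below $v$ everywhere for some $\theta=o(1)$. Decreasing $\theta$, we get $\varphi\ge-CM$.

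If $\eta=o(M)$, then \eqref{eq:green} and \eqref{eq:bal} show that $\varphi/M$ converges in $L^1$ to a positive multiple of $\mathcal G_0(\cdot,\infty)$. This function is not bounded below. Hence $M=O(\eta)$, and (a) follows from \eqref{eq:cPsi}.

\medskip\noindent\emph{Step 3: a lower barrier for $\ell\le\ell_0$.} Let $\bar\xi=\lim\xi\in\Pi$, and let $\underline w$ approximate $w_{\bar\xi}$ as in \eqref{eq:approx}. On $\{\lambda|\hat x|\le\rho_0\}$ consider
\[
\underline V=V_0+a\underline w+C_1aZ(x_n)\zeta-\theta\big(2-\lambda^2|\hat x|^2/\rho_0^2\big),\qquad\lambda^4\le\theta=o(1).
\]
Using \eqref{eq:neckh}, we compute
\begin{align*}
S_{g_\xi}[\underline V]-\frac{2\lambda^2}{\underline V}g_\xi={}&a\big(\partial^2\underline w+\chi(E+C_1\zeta\,dx_n^2)\big)+\frac{2\theta\lambda^2}{\rho_0^2}I\\
&+O\big(a(\rho_0^2+o(1))\jx^{-10}+\theta\lambda^2\big).
\end{align*}
The tangential part of $\partial^2\underline w+E$ lies in $\Gamma_{k-1}$ on $\Pi$. So for large $C_1$ we have $\partial^2\underline w+E+C_1\zeta\,dx_n^2\in\Gamma_k$ near $\Pi$. Away from $\Pi$ we have $\chi\to0$. By convexity of $\Gamma_k$, $\underline V$ is a strict subsolution of \eqref{eq:V} if $\rho_0$ is small.

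Decrease $\theta$ to $\lambda^4$ as in Step 2. Together with \eqref{eq:upper}, this gives
\begin{equation}\label{eq:two}
w_{\bar\xi}-o(1)\le w\le o(1)\ \text{ locally},\qquad|v-1|\le Ca\jx^{-8}+C\lambda^4,
\end{equation}
with $C$ universal.

\medskip\noindent\emph{Step 4: the limit of $w$.} Let $\bar\ell=\lim\ell\le\ell_0$. By \eqref{eq:two} and Lemma \ref{lem:IL}(b), $w$ is locally Lipschitz with universal constants. Let $w_\infty$ be its limit. Restrict $S_{g_\xi}[V]\in\Gamma_k$ to $\{x_n=0\}$, where $\chi=1$. In the coordinate $\hat x$, this hypersurface converges smoothly to $\Pi$. So $w_\infty+\bar\ell^2|\hat x|^2$ satisfies \eqref{eq:obst} for $\bar\xi$.

On a fixed large ball $B'$ containing the layer, replace $w$ by its mollification at scale $a^2$, and patch the two functions on a surrounding annulus. By (K1), $|\partial^2w|\le C/a$ on this annulus, so the patching errors are $O(a)$. Call the result $\check w$, and put $\check V=V_0+a\check w$. The averages of $|\partial^2w|$ over balls of radius $a^2$ are $O(a^{-2})$, because $w$ is Lipschitz and $|\partial^2w|\le C(\Delta_{g_\xi}w+C)$. So the averages of $|h||\partial^2w|$ tend to zero, as do those of $\chi$. Hence $\check V/a+o(1)|\hat x|^2$ is $k$-convex for the flat metric on bounded sets.

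It follows that $w_\infty+\bar\ell^2|\hat x|^2$ is $k$-convex. The gradient term of $S[\check V]$ is $O(a^2)$, so (K5) gives
\begin{equation}\label{eq:weak}
a^{-k}\sigma_k(S_{d\hat x^2}[\check V])\,d\hat x\rightharpoonup\nu_k[w_\infty+\bar\ell^2|\hat x|^2],
\end{equation}
with locally bounded total variation. As $\bar\ell\to0$, any limit of such functions $w_\infty$ belongs to $\mathcal K_{\bar\xi}(E)$ and is at least $w_{\bar\xi}$. So it equals $w_{\bar\xi}$. By compactness, the right side of \eqref{eq:weak} tends weakly to $\nu_k[w_{\bar\xi}]$ at a universal rate as $\bar\ell\to0$.

\medskip\noindent\emph{Step 5: proof of (c).} Use Case (B), and put $\rho_1=\lambda^{3/4}$. By \eqref{eq:flat}, $\kappa\le C\lambda^{2n/5-3}$. By \eqref{eq:two}, $|\varphi|=o(\rho^2)$ on $\{\rho\ge\rho_1/4\}$. So (K4) applies at the scale $\rho$ there. Linear estimates and \eqref{eq:bal0} then give
\begin{equation}\label{eq:decay}
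|\nabla^i\varphi|\le CM\rho^{2-n-i},\qquad i\le2,
\end{equation}
on $\{\rho\ge\rho_1/2\}$.

Let $\zeta_1$ be a cutoff equal to $1$ for $\rho\le\rho_1$ and to $0$ for $\rho\ge2\rho_1$. Put $\bar v=1+\zeta_1(\check V/V_0-1)$ and $\bar g=\bar v^{-2}g_p$. We apply (K6) to $\bar g$, with the fields $Y_0=(x-\xi)\cdot\partial_x$ and $Y_i=\lambda\partial_{x_i}$. Since $\dv_{\bar g}Y_i=-n(X_i+Y_i\log\bar v)$, this gives
\begin{equation}\label{eq:KW}
\int(X_i+Y_i\log\bar v)\,d\bar\nu=0,\qquad d\bar\nu=\frac{2^{k-1}}{k\binom nk}\Big(\sigma_k(A_{\bar g})-2^{-k}\binom nk\Big)dv_{\bar g}.
\end{equation}
The linearization of the density of $\bar\nu$ at $\bar v=1$ is $\mathcal L_0$. Below, $\simeq$ means equality up to $o(a^k\lambda^N)$ for $i=0$, and up to $o(a^k\lambda^{N+1})$ for $i\ge1$. Recall that $a\ge c\lambda^2$.

The annulus $\mathcal N=\{\rho_1\le\rho\le2\rho_1\}$ contributes to \eqref{eq:KW} an amount
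\[
\simeq\int_{\mathcal N}X_i\mathcal L_0(\zeta_1\varphi)=\int_{\{\rho\ge\rho_1\}}X_i\mathcal L_0\varphi\simeq\bc_i .
\]
By \eqref{eq:decay}, the errors here are $O(\kappa\rho_1^{n-2}+M^2\rho_1^{-n}+\kappa M|\log\lambda|+M\rho_1^n)$.

Between the mollified region and $\mathcal N$ we have $\bar v=v$, and (K1) gives $|\nabla^iv|\le C\rho^{-i}$ for $i\le 2$. So the weight in \eqref{eq:KW} is $O(1)$ for $i=0$ and $O(\rho)$ for $i\ge1$. Compare $\bar g$ with the solution $\hat g$ and use \eqref{eq:flat}. The density of $\bar\nu$ is at most $C\rho^{-2k}(\lambda^{2n/5}+a^{n/5}\jx^{-n^2})$, so this region contributes $\simeq0$.

For bounded $\hat x$ the weights are $1+o(1)$ and $2\lambda(\hat x_i+o(1))$, and
\[
\sigma_k(A_{\bar g})dv_{\bar g}=(2\lambda)^N\check V^{k-n}\sigma_k(S_{d\hat x^2}[\check V])\,d\hat x .
\]
Let $\zeta_2$ be a fixed cutoff equal to $1$ on the mollified region. By \eqref{eq:weak},
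\[
-\frac{(\bc_0,\ \bc_i/\lambda)}{c_*a^k\lambda^N}\longrightarrow\int(1,2\hat x_i)\,\zeta_2\,d\nu_k[w_\infty+\bar\ell^2|\hat x|^2]+O(\bar\ell^{2k}).
\]
Step 4 and \eqref{eq:cPsi} now give (c).

\medskip\noindent\emph{Step 6: proof of (b).} We have $m>0$ and $|D\Psi|\le C\Psi$. So (c) implies (b) when $\ell$ is below a universal constant $\ell_*$. For $\ell_*\le\ell\le\ell_0$, use Case (A). By \eqref{eq:two}, $|\varphi|\le Ca$. So on $\{\rho\ge C_2\sqrt a\}$, with $C_2$ large and universal, (K4) applies and
\[
|\varphi|_2\le C\min(a\rho^{-2},M\rho^{-n}),\qquad\mu\le CaM\rho^{-n-2}.
\]
The integral of $\mu$ over this region is at most $CM/C_2^2$, and the integral of $\rho\mu$ is at most $C\sqrt aM$. To treat the complement, integrate \eqref{eq:mu} against a cutoff and use $|\varphi|\le Ca$. The terms from $\mathcal L-\mathcal L_0$ are negligible by \eqref{eq:L1}. We find that the integral of $\mu$ there is at most $C(C_2)a^{n/2}$.

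By \eqref{eq:bal} and \eqref{eq:cPsi}, $M\le C\min(a^{n/2},\Psi)$. By \eqref{eq:bal0}, $|\bc_i|\le C\sqrt aM+C\eta$ for $i\ge1$. These constants are universal, and (b) follows from \eqref{eq:cPsi}. \qed

\section{Proof of Theorem \ref{main}}

For small $a$ the Schouten tensor of $g$ is positive definite. Suppose that $v_0^{-2}g$ has constant $\sigma_k$-curvature. At a minimum of $v_0$ its Schouten tensor is positive definite. So the constant is positive and, by connectedness, the metric is $k$-admissible. It therefore suffices to show that \eqref{eq:G} has no solution for small $a$. Suppose otherwise, and let $p$ be as in Lemma \ref{lem:bubble}.

\medskip\noindent\emph{Step 1: the solutions concentrate.} Suppose that $p$ converges in $\R^n\times(0,\infty)$. The measures $\mathcal M^{-1}|W[h^\flat]|^2dx$ converge to the measure $\varrho(y)dy$ on $\{z=0\}$, where
\[
\varrho=\mathcal M^{-1}\mathcal A^2L^{n-7}J,\qquad J=\int_{\R^{n-3}}|W[f_{R,\vartheta}H]|^2dz .
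\]
The auxiliary pieces disappear in this limit, and $\mathcal M^{-1/2}W[h^\flat]\rightharpoonup0$. By Lemma \ref{lem:Q}(b), $\Psi/\mathcal M$ converges, together with its first derivatives, to a multiple of $\int P_p^{n-4}\varrho\,dy$.

As $R_0\to\infty$, the integral $J$ is carried by the region $|z|\gg R$, where $f_0+\vartheta f_1\approx\frac25|z|^4$. So $R\partial_R\log J\to n+5$ and $\partial_\vartheta\log J\to0$. By \eqref{eq:param}, $\partial_s\log\varrho\le-N/2$. With $y^0=(-d_1,0,0)$, it follows that $(y-y^0)\cdot\nabla\varrho\le Cd\varrho$, where $C$ depends only on $n$. Therefore
\[
\big(\lambda\partial_\lambda+(\xi-y^0)\cdot\partial_\xi\big)\int P_p^{n-4}\varrho\,dy=\int P_p^{n-4}\big((7-n)\varrho+(y-y^0)\cdot\nabla\varrho\big)dy<0
\]
for small $d$. This contradicts Lemma \ref{lem:rough}. Hence $\lambda\to0$.

\medskip\noindent\emph{Step 2: the location of the bubble.} By Lemmas \ref{lem:rough} and \ref{lem:Q}(c), the normalized tensor $W[h^\flat]$ cannot converge locally to a constant. In particular it does not converge locally to zero, so $\xi$ tends to a point of $\supp h^\flat$ and no change of chart was made. Moreover,
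\begin{equation}\label{eq:loc}
\Psi\le C\lambda^{4-n}\int_{B(\xi,C\lambda)}|W[h^\flat]|^2dx .
\end{equation}
By \eqref{eq:mass} and tameness, $T(\xi)\ge c\lambda^{2n}$. Write $\xi=(y,z)$. If $\lambda=o(|z|+L)$, then \eqref{eq:Wlow} and \eqref{eq:h1} show that $W[h^\flat]$ is asymptotically constant at scale $\lambda$, which is excluded. So $\xi$ lies in the main piece, and
\[
q=(q',l):=(z,\lambda)/L(y)
\]
satisfies $1+|q'|=O(l)$. By \eqref{eq:loc}, $\Psi\le C\mathcal A^2l^{12}=O(a^k\lambda^N)$. Thus Lemma \ref{lem:fine} applies.

\medskip\noindent\emph{Step 3: reduction to the model.} Put
\[
\Psi^0(y,z,\lambda)=\mathcal A^2\,\psi_{R,\vartheta}\big((z,\lambda)/L\big),\qquad\mathfrak l=1+|\nabla s|+|\nabla\log\Xi|,
\]
with all coefficients evaluated at $y$. Then $\Psi^0\asymp\Psi$ by \eqref{eq:loc}, and $\mathfrak l\le C|\log\lambda|^2$.

If $\mathfrak l$ is bounded, let $r$ be small and fixed. Otherwise let $r=C_1/\mathfrak l$, with $C_1$ large and fixed. On $B(\xi,2r)$ the functions $s$ and $\log\Xi$ have bounded oscillation, and their $j$-th derivatives are $O(\mathfrak l^j)$. Let $h'$ be $h^\flat$ cut off between the radii $r$ and $2r$. By translation invariance, $\partial_y\Psi_{h'}$ is twice the bilinear form of $\Psi$ applied to $h'$ and $\partial_yh'$. Freezing the coefficients at $y$ shows that $\Psi_{h'}$, $D\Psi_{h'}$ and $\partial_y\Psi_{h'}$ agree with the same quantities for $\Psi^0$, up to $O(\lambda\mathfrak l^2\Psi)$.

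Next, \eqref{eq:Wlow} gives $\|h^\flat-h'\|_2\le C(\lambda/r)^2\Psi^{1/2}$. So by \eqref{eq:DW} and Lemma \ref{lem:Q}(b),
\[
|\Psi-\Psi_{h'}|+|D(\Psi-\Psi_{h'})|\le C\Psi^{far}+o(\Psi),\qquad|\partial_y(\Psi-\Psi_{h'})|\le C\Psi^{far}/r+o(\Psi).
\]
Here $\Psi^{far}=\int_{|x-\xi|>r}|W[h^\flat]|^2P_p^{n-4}dx\le C\Psi$, and $C$ is independent of $C_1$.

If $\mathfrak l$ is bounded, or if $q$ is bounded and $\Xi\ge\frac14$, then \eqref{eq:mass} gives $\Psi^{far}=O(\lambda\Psi)$. In these two situations,
\begin{equation}\label{eq:freeze}
|\Psi-\Psi^0|+|D(\Psi-\Psi^0)|+|\partial_y(\Psi-\Psi^0)|=o(\Psi).
\end{equation}
In general, since $C_1$ is arbitrary,
\begin{equation}\label{eq:freeze2}
\partial_y\Psi=\partial_y\Psi^0+o(\mathfrak l\Psi).
\end{equation}

\medskip\noindent\emph{Step 4: $q$ is close to $q_*$.} Put $\mathsf a=(q\cdot\nabla_q+R\partial_R)\log\psi$ and $\mathsf b=R\partial_R\log\psi$. Then
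\begin{equation}\label{eq:dPsi0}
d_y\log\Psi^0=-N\,ds+2\,d\log\Xi-dy_2-\mathsf a\,d\log L+\mathsf b\,d\log(RL)+\partial_\vartheta\log\psi\,d\vartheta .
\end{equation}
We distinguish two cases.

\smallskip
(1) $|y'|\ge d$, or $y_1\le-d_1$, or $|q|\ge\sqrt{R_0}$. By \eqref{eq:param} and Lemma \ref{lem:model}(b),(d), the total coefficient of $ds$ in \eqref{eq:dPsi0} is at most $-N/2$ wherever $ds\ne0$. Also $\partial_{y_1}\Xi=0$ at such points. So $|d_y\log\Psi^0|\ge\mathfrak l/2-C$, with $C$ depending only on $n$. By \eqref{eq:freeze2} and Lemma \ref{lem:fine}, $\mathfrak l$ is bounded. Then \eqref{eq:freeze} gives $\mathfrak l\le2(C+C_0)+1$. For small $d$, this forces $\Xi\ge\frac14$ and $s\le s_0$.

\smallskip
(2) Otherwise $\Xi=1$ and $|q|\le\sqrt{R_0}$.

\smallskip
In both cases \eqref{eq:freeze} holds. By Lemmas \ref{lem:rough} and \ref{lem:model}(e), $l\ge c(1+|q'|)$ with $c$ independent of $K$. If $|q|\ge r_1$ in case (1), then Lemmas \ref{lem:model}(c) and \ref{lem:rough} give
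\begin{equation}\label{eq:down}
\lambda\partial_\lambda\Psi\le-c\Psi .
\end{equation}
In that event Lemma \ref{lem:fine}(a) gives $\ell\le\ell_0$, and so $l\le C\ell_0/\ell_1$.

Thus $q$ always lies in a compact set independent of $K$. Hence $\Psi\ge cKa^k\lambda^N$, and Lemma \ref{lem:fine} gives
\begin{equation}\label{eq:small}
|\nabla_q\log\psi|+|d_y\log\Psi^0|\le C/K,
\end{equation}
with $C$ independent of $K$.

Suppose that $|q|\ge r_1$. In case (1), \eqref{eq:small} contradicts \eqref{eq:down}. In case (2), we have $\mathsf a-\mathsf b=O(1/K)$. Then \eqref{eq:dPsi0}, \eqref{eq:param} and Lemma \ref{lem:model}(c) give $\partial_{y_2}\log\Psi^0\le-\frac12$, which again contradicts \eqref{eq:small}. So $|q|\le r_1$, and by Lemma \ref{lem:model}(a),
\[
q=q_*+O(1/K),\qquad\Xi\ge\tfrac14,\qquad\ell\le3\ell_1 .
\]

\medskip\noindent\emph{Step 5: the contradiction.} Put
\[
\mathcal V=\mathcal A^2\psi_*=Ka^k(\ell_1\sqrt a\,e^{-s})^N\Xi^2e^{U/K},\qquad\lambda_*=L\,l_*(R,\vartheta).
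\]
Then $\Psi^0=\mathcal V\,\bar\psi_{R,\vartheta}((z,\lambda)/\lambda_*)$, where each $\bar\psi_{R,\vartheta}$ has a critical point at $(0,1)$ with value $1$. So at our point the derivatives of $\bar\psi$ in $\log R$ and $\vartheta$ are $O(K^{-2})$.

Consider tangent vectors of $\R^3$ on which $|dy|+|dt|\le3$. On them, $ds=O(1/K)$ and $d\log\lambda_*=d\tau+O(1/K)$. By \eqref{eq:freeze},
\[
d_y\Psi=\Psi^0\,d\log\mathcal V-(\lambda\partial_\lambda\Psi)\,d\log\lambda_*+O(K^{-2}\Psi)+o(\Psi).
\]
Also $\Psi^0=Ka^k\lambda^Ne^{-N\tau}\Xi^2(1+O(1/K))$. Choose $\ell_1=\ell_\varepsilon/3$ and insert Lemma \ref{lem:fine}(c). On these vectors we obtain
\begin{equation}\label{eq:final}
dU-\tfrac12\bar\Theta\,dt+2K\,d\log\Xi+\Xi^{-2}\Theta=O(\varepsilon)+O(1/K)+o(1),
\end{equation}
where the constant in $O(\varepsilon)$ depends only on $n$ and $k$.

First apply \eqref{eq:final} in the directions $y'$. The vector $\nabla_{y'}U+2K\nabla_{y'}\log\Xi$ is bounded independently of $\Lambda$. Where $|y'|\ge d$, both of its terms point toward the origin, and elsewhere the second term vanishes. So $|y'-\gamma(t)|\le C/\Lambda$, and $\zeta=1$ near $y'$.

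Now let $t'=dt/dy_1\ge0$, and apply \eqref{eq:final} to the vector $(\partial_{y_1}+t'\dot\gamma(t))/(1+t')$. This vector annihilates $|y'-\gamma(t)|^2$. We have $\partial_{y_1}\Xi\ge0$, and $\Xi=1$ if $t'>0$. So the left side of \eqref{eq:final} is at least
\[
\frac1{1+t'}\Big(\Lambda-16\sup|\Theta|+t'\big(\dot\varpi(t)+\Theta_y(\dot\gamma(t))-\tfrac12\bar\Theta\big)\Big).
\]
For $\Lambda$ large and $d_1$ small, $y$ is close to $\gamma(t)$. By the continuity of $\Theta$ and the choice of $\varpi$, the last expression is then at least $\bar\Theta/4$. By \eqref{eq:circ}, this contradicts \eqref{eq:final} once $\varepsilon$ is small, $K$ is large and $a$ is small. The theorem is proved. \qed

\end{document}
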